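\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsubsection}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
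\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Higher direct images for complete intersections]{Higher direct images of the structure sheaf for local complete intersections in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a resolution $\pi:X\to Y$ of a normal local complete intersection over an arbitrary field is rational if and only if $\pi_*\omega_X=\omega_Y$. We also show that the cohomology of the structure sheaf and of the dualizing sheaf is a proper birational invariant of flat schemes over a field or a Dedekind domain whose geometric fibres are uniformly klt local complete intersections. Neither resolution of singularities nor a Frobenius splitting is used.
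\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
In characteristic zero a Cohen--Macaulay variety $Y$ has rational singularities as soon as $\pi_*\omega_X=\omega_Y$ for one resolution $\pi:X\to Y$. The reason is the vanishing theorem of Grauert and Riemenschneider, which fails in positive characteristic. Chatzistamatiou and R\"ulling \cite{CR1} nevertheless proved that the cohomology of $\OO$ and of $\omega$ is a proper birational invariant of smooth varieties over a perfect field, and of their tame quotients. In this article we extend their theorem to local complete intersections with canonical singularities.

Let $B$ be the spectrum of a field or of a Dedekind domain. The schemes in our theorems are separated and of finite type over $B$. Let $Y$ be a normal local complete intersection over an algebraically closed field, and let $A_Y(E)$ be the log discrepancy of a prime divisor $E$ over $Y$. Ideals on $Y$ are assumed non-zero on every component, and exponents are rational. A pair $(Y,\fa^t)$, $t\ge0$, is \emph{uniformly klt} if for every ideal $\fb$ there is an $\epsilon>0$ with
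\[A_Y(E)\ge t\ord_E\fa+\epsilon\ord_E\fb\quad\text{for all }E.\]
For $t=0$ we say that $Y$ is uniformly klt. If $Y$ has a resolution, this just means that $Y$ is canonical (Lemma \ref{uniform}).

We call an integral flat $B$-scheme \emph{mild} if its geometric fibres are normal, uniformly klt local complete intersections. A \emph{tame quotient} of a mild scheme $X_1$ is a normal integral scheme $X$ with a finite surjection $X_1\to X$ whose degree is invertible on $X$. Mild schemes are tame quotients of themselves. The main results are:

\begin{introthm}\label{thm1}
Let $X$ and $Y$ be tame quotients of mild $B$-schemes.
\begin{enumerate}
\item Let $f:X\to S$ and $g:Y\to S$ be $B$-morphisms. Suppose that some integral $S$-scheme has proper birational $S$-morphisms to $X$ and to $Y$. Then for all $i$ there are isomorphisms of $\OO_S$-modules
\[R^if_*\OO_X\cong R^ig_*\OO_Y,\qquad R^if_*\omega_X\cong R^ig_*\omega_Y.\]
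\item If $\pi:Y'\to Y$ is proper and birational and $Y'$ is pseudo-rational, for instance regular, then $R\pi_*\OO_{Y'}=\OO_Y$ and $R\pi_*\omega_{Y'}=\omega_Y$.
\end{enumerate}
\end{introthm}

\begin{introthm}\label{thm2}
Let $Y$ be a normal integral local complete intersection over an arbitrary field, and let $\pi:X\to Y$ be proper and birational with $X$ regular. The following are equivalent:
\[\text{\rm(1) }\pi_*\omega_X=\omega_Y,\qquad \text{\rm(2) }R\pi_*\OO_X=\OO_Y,\qquad \text{\rm(3) }R\pi_*\omega_X=\omega_Y.\]
\end{introthm}

Thus for local complete intersections the obvious necessary condition for a resolution to be rational is sufficient, in every dimension and characteristic. Some restriction on $Y$ is needed, since terminal singularities in characteristic $p$ need not be Cohen--Macaulay \cite{To}. If $\dim B=1$, Theorem \ref{thm1}(2) is a version of Elkik's theorem on deformations of rational singularities \cite{El} in positive and mixed characteristic. We also prove a version of Theorem \ref{thm2} for pairs and two results on log canonical singularities.

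Both theorems are classical in characteristic zero. Theorem \ref{thm1} contains the main theorem of \cite{CR1} and its extension to smooth schemes over a Dedekind domain by Amazeen \cite{Am}. Projective birational morphisms of excellent regular schemes are treated in \cite{CR2}. For singular targets, Ishii and Yoshida \cite{IY} prove the vanishing of $R^1\pi_*\OO_X$, and Baudin, Kawakami and R\"osler \cite{BKR} prove that Cohen--Macaulay klt singularities of dimension three are rational. Birational invariance for all pseudo-rational schemes was announced by Kov\'acs \cite{Ko}, but is not regarded as established; see \cite{Ba}. What we do not prove is listed in \ref{questions}.

Let us sketch the method. We compute on the space of all valuations, which is a birational invariant. Inversion of adjunction and a Koszul complex reduce the problem to an ideal $\fa$ on an affine space. There we must show that the sheaf $\sN_t$ of functions $h$ with $|h||\fa|^t\le1$ has no higher cohomology if $t$ is below the log canonical threshold. For small $t$ this is a computation on a disc over a valuation ring.

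To lower $t$, we move the generic point along a polynomial curve on which $|\fa|$ first stays bounded from below and then grows. The maximum principle shows that every class in $H^i(\sN_t)$ comes from $H^i(\sN_{t-\delta})$. Such a curve exists because the jet schemes of $\fa$ are small. It is only defined over an extension of the function field, and extensions of degree divisible by $p$ may kill cohomology. The main point is to find the curve over the function field of a variety with $\chi(\OO)$ prime to $p$. We do this by showing that a Hilbert series still has a pole after reduction modulo $p$.

In \S1 we collect what we need about spaces of valuations. In \S2 we treat ideals in a polynomial ring. Theorems \ref{thm1} and \ref{thm2} are proved in \S3, and log canonical singularities are the subject of \S4.

\section{Cohomology of spaces of valuations}

\subsection{Weights}
\subsubsection{}\label{val}
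For a subring $A$ of a field $K$, let $\Val(K/A)$ be the spectral space of valuation rings $W$ of $K$ which contain $A$. Its structure sheaf $\OO$ has stalk $W$ at $W$. If $K$ is finitely generated over the fraction field of $A$, this ringed space is the limit of the \emph{models} of $K/A$, that is, of the integral projective $A$-schemes with function field $K$.

We use the standard compatibility of cohomology with limits of spectral spaces and with filtered colimits of sheaves \cite{St}. In particular, let $L/K$ be an extension, $U\subset\Val(L/A)$ a quasi-compact open subset, and $\pr:U\to\Val(K/A)$ the restriction map. Then
\[(R^i\pr_*\sF)_W=H^i(U\cap\Val(L/W),\sF).\]
For an integral scheme $X$, the spaces attached to its affine open subsets glue to a space $\rho:\hat X\to X$. It is the limit of all integral schemes which are proper and birational over $X$.

\begin{definition}
We write valuations multiplicatively, with values in divisible groups. For a finite set $P\subset K$ containing a non-zero element, put $|P|=\max_{a\in P}|a|$. We use the same notation for a finitely generated ideal of $A$. A \emph{weight} on $\Val(K/A)$ is a function $\varphi=\prod|P_i|^{t_i}$ with $t_i\in\Q$. We denote by $\OO(\varphi)$ the sheaf of those $h\in K$ which satisfy $|h|\varphi\le1$.
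\end{definition}

The maximum and the minimum of two weights are weights, and the sets $\{\varphi\le\psi\}$ are quasi-compact and open. If $\varphi\le\psi$, then $\OO(\psi)\subset\OO(\varphi)$.

\begin{lemma}\label{cd}
Let $L/K$ be finitely generated of transcendence degree $e$.
\begin{enumerate}
\item For a valuation ring $W$ of $K$ and any weight $\varphi$ on $\Val(L/W)$, we have $H^i(\Val(L/W),\OO(\varphi))=0$ for $i>e$.
\item If $e=0$ and $[L:K]$ is invertible in $A$, then for a weight $\varphi$ on $\Val(K/A)$ the map $\OO(\varphi)\to R\pr_*\OO(\varphi)$ has a left inverse.
\end{enumerate}
\end{lemma}
\begin{proof}
The direct image of $\OO(\varphi)$ on a model is quasi-coherent. Indeed, let $b$ be a function on an affine open subset, and suppose $|h|\varphi\le1$ wherever $|b|=1$. Then every valuation centred on this subset satisfies $|b^nh|\varphi\le1$ for some $n$, and by quasi-compactness one $n$ suffices. The models of $L/W$ have fibres of dimension $e$, so quasi-coherent sheaves on them have no cohomology in degrees $>e$. Passing to the limit gives (1). In (2) we therefore have $R\pr_*=\pr_*$, and we use the normalized trace.
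\end{proof}

\subsection{Discs and annuli}
For $s=0$ the next statement is a form of the known acyclicity of discs; compare \cite{vdP} and the projective bundle formula in \cite{EM}. The condition $sD<1$ is the one in Skoda's integrability lemma. We write $\|\sum h_j\tau^j\|_R=\max|h_j|R^j$, and we take the maximum for a finite set of polynomials.

\begin{proposition}\label{disc}
Let $W$ be a valuation ring of a field $L$. Let $\lambda$ and $R_1\le R_2$ be weights on $\Val(L/W)$, where we also allow $R_1=0$. Let $P\subset L[\tau]$ be a finite set of polynomials of maximal degree $D$, and let $s\ge0$ with $sD<1$. Put
\[U=\{R_1\le|\tau|\le R_2\}\subset\Val(L(\tau)/W),\qquad\varphi=\lambda|P|^s.\]
Then $H^i(U,\OO(\varphi))=0$ for $i>0$. Moreover:
\begin{enumerate}
\item If $R_1=0$, then $H^0$ consists of the $h\in L[\tau]$ with $\lambda\|h\|_{R_2}\|P\|_{R_2}^s\le1$.
\item If $R_1\neq0$ and $s=0$, then $H^0$ consists of the $h\in L[\tau^{\pm1}]$ with $\lambda\|h\|_{R_1}\le1$ and $\lambda\|h\|_{R_2}\le1$.
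\end{enumerate}
\end{proposition}
\begin{proof}
The points of $\fP=\Val(L(\tau)/W)$ which contain $L$ form a copy of $\PP^1_L$. Since $sD<1$, a section over $U$ has no pole on $U\cap\PP^1_L$. Hence it is a polynomial, resp.\ a Laurent polynomial. The Gauss valuations of radius $R_2$, and of radius $R_1$ if $R_1\ne0$, lie in $U$. This gives (1) and (2).

\emph{1st Step: $H^1(\fP,\OO(\psi))=0$ for $\psi=\varphi\cdot\max(1,|\tau|/R_2)^{1-sD}$.}
Let $(h_{ab})$ be a cocycle for a finite covering by quasi-compact open sets $U_a$. The restriction of $\OO(\psi)$ to $\PP^1_L$ is $\OO(-\infty)$. So $h_{ab}=h_a-h_b$, with $h_a$ a section of $\OO(-\infty)$ on $U_a\cap\PP^1_L$. We claim that $|h_a|\psi\le1$ on $U_a$.

This can be checked after extending $W$ to an algebraic closure of $L$, and for one element of $P$ at a time. So we may assume that $L$ is algebraically closed, that $\lambda=R_2=1$, and that $P$ is one polynomial of degree $\le D$. The covering comes from a model $X\to\PP^1_W$ with generic fibre $\PP^1_L$. Over a valuation ring with algebraically closed fraction field, a flat curve with smooth generic fibre has a semistable modification \cite[Theorem 1.5]{Te}. We may therefore assume that $X$ is semistable. Its closed fibre $X_0$ is reduced and connected. The local rings of $X$ at the generic points $\xi$ of $X_0$ are valuation rings with the same value group as $W$.

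Choose $n\ge1$ with $ns\in\Z$, and let $\sL$ be the pullback of $\OO(-n(1-sD)\infty)$ to $X$. Then $H_a=P^{ns}h_a^n$ is a local section of $\sL\otimes L$ of norm $(|h_a|\psi)^n$. Let $\mu$ be the maximum of $1$ and the values of $|h_a|\psi$ at the points $\xi\in U_a$, for all $a$. Choose $c\in W$ with $|c|=\mu^{-n}$.

The section $cH_a$ is integral at every point $x\in X_0$ of its chart. Indeed, $ucH_a$ is integral for some $u\in\OO_{X,x}$ which vanishes at no $\xi$. Such a $u$ is a non-zero divisor on $X_0$, so $\OO_{X,x}/u$ is flat over $W$, and integrality of $cH_a$ follows.

Suppose $\mu>1$. Since $|h_a-h_b|\psi\le1$, the reductions of the $cH_a$ agree at the points $\xi$. They glue to a non-zero section of $\sL$ on $X_0$. This is impossible, because $\sL$ has degree $\le0$ on all components and degree $<0$ on one of them. Thus $\mu=1$, and the claim holds at all valuations centred on $X_0$. Every point of $\fP$ specializes to such a valuation, and $|h_a-h_b|\psi\le1$ on overlaps. So the claim holds everywhere.

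\emph{2nd Step.} Put $\psi_j=\psi\cdot(R_2/|\tau|)^j$ for $j\ge0$. If $R_1\ne0$, put also $\psi_j=\psi\cdot(R_1/|\tau|)^j$ for $j<0$. Up to multiplication by $\tau^j$ and a change of $\lambda$, the sheaf $\OO(\psi_j)$ is that of the first step. For any two weights there is an exact sequence
\[0\to\OO(\max(\psi',\psi''))\to\OO(\psi')\oplus\OO(\psi'')\to\OO(\min(\psi',\psi''))\to0.\]
By Lemma \ref{cd}, all finite sums of the $\OO(\psi_j)$ inside $L(\tau)$ therefore have no higher cohomology. The same holds for $\sum_j\OO(\psi_j)$.

It remains to identify this sum with $R\iota_*(\OO(\varphi)|_U)$, where $\iota:U\to\fP$ is the inclusion. On $U$ this is clear. A point with $|\tau|>R_2$ has a smallest overring in $U$, obtained by inverting an element whose value is a positive power of $R_2/|\tau|$. So the higher direct images vanish at this point, and the stalk of the direct image is
\[\{h\;:\;|h|\psi\le(|\tau|/R_2)^j\text{ for some }j\ge0\}.\]
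The points with $|\tau|<R_1$ are treated in the same way.
\end{proof}

\begin{corollary}\label{polydisc}
Let $\varphi$ and $R$ be weights on $\Val(K/A)$.
\begin{enumerate}
\item Let $P\subset K[y_1,\dots,y_r]$ be a finite set of polynomials of degree $\le D$, let $P_0$ be the set of their coefficients, and let $s\ge0$ with $sD<1$. For the projection from $\Val(K(y)/A[y])$ we have
\[R\pr_*\OO(\varphi|P|^s)=\bigoplus_{\nu}\OO(\varphi|P_0|^s)\,y^\nu.\]
\item For the projection from $\{|v|=R\}\subset\Val(K(v)/A)$ we have
\[R\pr_*\OO(\varphi)=\bigoplus_{j\in\Z}\OO(\varphi R^j)\,v^j.\]
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Proposition \ref{disc} to the stalks, one variable at a time.
\end{proof}

\subsection{Euler characteristics prime to $p$}
The use of Euler characteristics in place of degrees of closed points follows Esnault, Levine and Wittenberg \cite{ELW}. Fix a prime $p$.

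\begin{definition}
An extension $L/K$ is \emph{admissible} if $L$ is the function field of an integral projective $K$-scheme $Z$ such that $\chi(Z',\OO_{Z'})$ is prime to $p$ for every projective birational morphism $Z'\to Z$ with $Z'$ integral.
\end{definition}

\begin{lemma}\label{euler}
\begin{enumerate}
\item If a projective $K$-scheme carries a coherent sheaf with Euler characteristic prime to $p$, then it has a point with admissible residue field.
\item Let $A$ be a noetherian domain over $\Z_{(p)}$ with fraction field $K$, let $0\ne v\in A$, and let $L/K$ be admissible. Then the following map is injective for all $i$:
\[H^i(\Val(K/A),\OO/v)\to H^i(\Val(L/A),\OO/v).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By d\'evissage there is an integral closed subscheme $Z$ with $p\nmid\chi(\OO_Z)$. Take a minimal one. Then every coherent sheaf supported on a proper closed subset of $Z$ has Euler characteristic divisible by $p$. Hence $\chi(\OO_{Z'})\equiv\chi(\OO_Z)$ modulo $p$ for every $Z'$.

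(2) Suppose that $\alpha\in H^i(X,\OO_X/v)$, with $X$ a model of $K/A$, vanishes on a model $h:T\to X$ of $L/A$. We may assume that the generic fibre of $h$ maps to $Z$. After blowing up $X$ and taking the strict transform, we may assume that $h$ is flat \cite[I, 5.2.2]{RG}. Then $\mathcal P=Rh_*\OO_T$ is a perfect complex of rank prime to $p$. The unit, the cup product and the trace give maps
\[\OO_X\to\mathcal P\to R\mathcal Hom(\mathcal P,\mathcal P)\to\OO_X,\]
whose composition is this rank. So $\OO_X/v\to\mathcal P\otimes^L\OO_X/v=Rh_*(\OO_T/v)$ has a left inverse, and $\alpha=0$.
\end{proof}

\section{Ideals in a polynomial ring}

In this section $\Lambda$ is a field or a discrete valuation ring, $k$ is its fraction field, and $p$ is a prime such that $\Lambda$ is a $\Z_{(p)}$-algebra. We put $x=(x_1,\dots,x_n)$ and $\fA=\Val(k(x)/\Lambda[x])$.

\subsection{The statement}
\subsubsection{}
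Let $\fa$ be an ideal on a smooth variety of dimension $n$ over a perfect field, and let $J_m(\fa)$ be the scheme of $m$-jets of its zero scheme. The log canonical threshold $\lct(\fa)=\inf_EA(E)/\ord_E\fa$ satisfies
\begin{equation}\label{jets}
\lct(\fa)=n-\sup_{m\ge0}\frac{\dim J_m(\fa)}{m+1},
\end{equation}
and it is positive if $\fa\ne0$. This is due to Musta\c t\u a \cite{Mu} in characteristic zero and to Zhu \cite[Theorem B and \S3]{Zh} in general. For an ideal $\fa\subset\Lambda[x]$, we let $\lct(\fa)$ be the minimum of the thresholds on the geometric fibres.

\begin{thm}\label{affine}
If $\fa\subset\Lambda[x]$ and $0\le t<\lct(\fa)$, then $R\Gamma(\fA,\OO(|\fa|^t))=\Lambda[x]$.
\end{thm}

\subsection{A curve through the generic point}
\subsubsection{}\label{setup}
Assume that $\fa=(f_1,\dots,f_r)$, with $r\ge2$, satisfies $\lct(\fa)>1$. Introduce variables $y_1,\dots,y_r$ and put
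\[z=(x,y),\qquad N=n+r,\qquad g=\sum_i y_if_i(x)\in\Lambda[z].\]
For $m\ge1$, let $C=\Lambda[z,z_1,\dots,z_m]$, where $z$ has degree $0$ and $z_j$ is an $N$-tuple of variables of degree $j$. For $F\in\Lambda[z]$ write
\[F(z+z_1\tau+\dots+z_m\tau^m)=\sum_jF^{(j)}\tau^j.\]
Then $F^{(j)}\in C$ is homogeneous of degree $j$.

\begin{proposition}\label{curve}
There is an $m\ge1$ with the following property. For every field $K\supset k(z)$ there are an admissible extension $L/K$ and a non-zero $\zeta=(\zeta_1,\dots,\zeta_m)\in(L^N)^m$ such that:
\begin{enumerate}
\item $g^{(j)}(\zeta)=0$ for $1\le j\le m$.
\item With $R_0=(\max_j|\zeta_j|^{1/j})^{-1}$, we have on $\Val(L/\Lambda[z])$
\[\max_{1\le i\le r,\ 0\le j\le m}|f_i^{(j)}(\zeta)|\,R_0^j=1.\]
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $1<\lambda\le\min(2,\lct(\fa))$, and let $m=p^a$. Put $e_0=1$ and $e_\ell=p^\ell-p^{\ell-1}$, so that $e_0+\dots+e_\ell=p^\ell$. With $v_p$ the $p$-adic valuation, we have
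\[\Sigma:=\sum_{j=1}^mp^{v_p(j)}=\sum_{\ell=0}^ae_\ell\frac m{p^\ell}=m\Bigl(1+a\,\frac{p-1}p\Bigr).\]
Let $F_0\subset\Spec C$ be defined by the $f_i^{(j)}$ with $0\le j\le m$. Let $F_\ell\subset F_0$ be defined by $z_j=0$ for all $j$ not divisible by $p^\ell$. Thus $F_{a+1}$ consists of the constant jets. For $\ell\le a$, substituting $\tau^{p^\ell}$ for $\tau$ identifies $F_\ell$ with the scheme of $(m/p^\ell)$-jets of $\fa\Lambda[z]$ over $\Lambda$. By \eqref{jets},
\[\dim F_\ell\le d_\ell:=(N-\lambda)(m/p^\ell+1)+1.\]

\emph{1st Step: Given finitely many homogeneous primes in $F_0\setminus F_{\ell+1}$, there is a homogeneous $h\in C$ outside all of them with $v_p(\deg h)=\ell$.}
We keep only the maximal ones among these primes, say $\fq_1,\dots,\fq_u$. Choose a homogeneous $a_i\notin\fq_i$ which lies in the other $\fq_j$. Some variable of positive degree not divisible by $p^{\ell+1}$ lies outside $\fq_i$. A suitable power $b_i$ of it has $v_p(\deg b_i)=\ell$. The degree of $a_i^{p^{\ell+1}}b_i$ also has valuation $\ell$. Raise these elements to powers prime to $p$ to make their degrees equal, and add them.

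\emph{2nd Step: Cutting away $F_0$.}
We construct homogeneous elements $h_1,h_2,\dots$ as follows. Put
\[V_i=\bigl(F_0\cap V(h_1,\dots,h_i)\bigr)\setminus F_{a+1}.\]
If $V_{i-1}\ne\emptyset$, let $\ell_i$ be the largest $\ell$ with $V_{i-1}\cap F_\ell\neq\emptyset$. By the first step there is an $h_i$ with $v_p(\deg h_i)=\ell_i$ which vanishes at no generic point of any of the sets $V_{i-1}\cap F_\ell$.

By induction, $\dim(V_{i-1}\cap F_\ell)\le d_\ell-(i-1)$ whenever this set is non-empty. Hence $\ell_i\ge\ell$ implies $i\le d_\ell+1$. The process stops with $V_\nu=\emptyset$, and
\[\sum_{i=1}^\nu p^{\ell_i}=\sum_{\ell=0}^ae_\ell\cdot\#\{i:\ell_i\ge\ell\}\le(N-\lambda)(\Sigma+m)+2m.\]

\emph{3rd Step: The Hilbert series.}
Let $H_\bullet$ be the Koszul homology of
\[h_1,\dots,h_\nu,\ g^{(1)},\dots,g^{(m)}\]
on $C_K=C\otimes_{\Lambda[z]}K=K[z_1,\dots,z_m]$. Then
\[\sum_{i,w}(-1)^i\dim_K(H_i)_w\,T^w=\frac{\prod_{i=1}^\nu(1-T^{\deg h_i})}{\prod_{j=1}^m(1-T^j)^{N-1}}.\]
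Modulo $p$, the polynomial $1-T^j$ vanishes at $T=1$ to order exactly $p^{v_p(j)}$. So the reduction of this series has a pole at $T=1$ of order at least
\[(\lambda-1)\Sigma-(N-\lambda+2)m.\]
Since $\Sigma/m$ tends to infinity with $a$, we can fix $a$, independently of $K$, such that this number is positive.

The series is then not a polynomial modulo $p$. Hence for some $i$ there are arbitrarily large $w$ with $p\nmid\dim(H_i)_w$. For large $w$, this dimension is the Euler characteristic of the coherent sheaf attached to $H_i(w)$ on
\[\Proj C_K/(h_1,\dots,h_\nu,g^{(1)},\dots,g^{(m)}).\]
By Lemma \ref{euler}(1) this scheme has a point $\fq$ with admissible residue field $L$. Inverting the non-zero homogeneous elements of $C_K/\fq$ gives a ring $L[\xi^{\pm1}]$. Setting $\xi=1$, we obtain a non-zero $\zeta$ with $h_i(\zeta)=0$ for all $i$ which satisfies (1).

\emph{4th Step: Proof of {\rm(2)}.}
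Extend a given valuation to an algebraic closure of $L$, and choose $\mu$ with $|\mu|=R_0$. The point $(z,\mu\zeta_1,\dots,\mu^m\zeta_m)$ is integral. Its reduction is a non-constant jet at which all $h_i$ vanish. Since $V_\nu=\emptyset$, this jet does not lie in $F_0$, which is (2).
\end{proof}

\subsection{Lowering the exponent}

\begin{proposition}\label{lower}
If $\lct(\fa)>1$ and $0\le t<1$, then $R\Gamma(\fA,\OO(|\fa|^t))=\Lambda[x]$.
\end{proposition}
\begin{proof}
We keep the notation of \ref{setup} and write $\sN_t=\OO(|\fa|^t)$. Let $m$ be as in Proposition \ref{curve}, and choose $s>0$ with $sm\deg f_i<1$ for all $i$. The coefficients of the $f_i$ generate the unit ideal of $\Lambda$. So for $t\le s$ the assertion follows from Corollary \ref{polydisc}(1).

Let $s\le t<1$, and let $q\ge(2m+1)/s$ be an integer with $qt\in\Z$. We will show that
\begin{equation}\label{jump}
H^i(\fA,\sN_t)\to H^i(\fA,\sN_t/\sN_{t-1/q})
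\end{equation}
is zero for all $i$. Then $H^i(\sN_{t-1/q})\to H^i(\sN_t)$ is surjective. Finitely many such steps, with the same $q$, reduce us to the case $t\le s$.

\emph{1st Step: Change of the field.}
Let $v$ be a further variable, and put
\[A=\Lambda[z,v,(v^q/g)^{\pm1}],\qquad K=k(z,v).\]
Choose $L$ and $\zeta$ as in Proposition \ref{curve}. On $\Val(K/A)$ and on $\Val(L/A)$ consider
\[\sQ=\OO(|g|^t)/\OO(|g|^{t-1/q})\cong\OO/v.\]
Since $|g|\le|\fa|$, there are natural maps
\[H^i(\fA,\sN_t/\sN_{t-1/q})\to H^i(\Val(K/A),\sQ)\to H^i(\Val(L/A),\sQ).\]
The second is injective by Lemma \ref{euler}(2). For the first, push forward along the circle $|v|=|g|^{1/q}$ and then along the variables $y$. The polynomial $g$ is linear in $y$ with coefficients $f_i$, and $0\le t-1/q<t<1$. So Corollary \ref{polydisc} shows that $\sN_t/\sN_{t-1/q}$ is a direct summand of the derived direct image of $\sQ$. It therefore suffices to prove that the natural map
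\begin{equation}\label{natural}
H^i(\fA,\sN_t)\to H^i(\Val(L/A),\sQ)
\end{equation}
is zero.

\emph{2nd Step: A family of discs.}
Put $\theta=2/(2m+1)$ and $R=R_0|g|^\theta$, and let
\[\fD=\{|\tau|\le R\}\subset\Val(L(\tau)/A),\qquad\pr:\fD\to\Val(L/A).\]
The map $\pr$ has the section $e(W)=\{h\in L[\tau]_{(\tau)}:h(0)\in W\}$. The coordinates of
\[z(\tau)=(x(\tau),y(\tau))=z+\zeta_1\tau+\dots+\zeta_m\tau^m\]
are integral on $\fD$. Hence the embedding $k(x)\to L(\tau)$, $x\mapsto x(\tau)$, induces a map $\gamma:\fD\to\fA$. The composition $\gamma\circ e$ is the natural projection.

Let $P$ be the set of polynomials $f_i(x(\tau))\in L[\tau]$. By Proposition \ref{curve}(2),
\begin{equation}\label{gain}
\|P\|_R\ge|g|^{m\theta}.
\end{equation}
By homogeneity, $|g^{(j)}(\zeta)|R_0^j\le1$ for all $j$. So Proposition \ref{curve}(1) gives $|g(z(\tau))-g|\le|g|^{(m+1)\theta}$ on $\fD$. As $(m+1)\theta>1$, we obtain
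\begin{equation}\label{bound}
|g|=|g(z(\tau))|\le|P|\quad\text{on the closed subset }\{|g|<1\}\text{ of }\fD.
\end{equation}

\emph{3rd Step: A factorization.}
Put $\varphi=|g|^{t-s}|P|^s$ and $\sG=\OO(\varphi)/v\OO(\varphi)$ on $\fD$. The sheaf $\sG$ is supported on $\{|g|<1\}$. At the points of this set we have $\OO(|P|^t)\subset\OO(\varphi)$, by \eqref{bound}. Thus pullback of functions defines a map $\gamma^{-1}\sN_t\to\sG$. Since $|g|\le|\fa|$, evaluation at $\tau=0$ maps $e^{-1}\OO(\varphi)$ to $\OO(|g|^t)$, and hence $e^{-1}\sG$ to $\sQ$. Therefore \eqref{natural} factors as
\[H^i(\fA,\sN_t)\xrightarrow{\gamma^*}H^i(\fD,\sG)\xrightarrow{e^*}H^i(\Val(L/A),\sQ).\]

\emph{4th Step: $e^*=0$.}
By the choice of $s$, Proposition \ref{disc} applies to $\OO(\varphi)$. It gives
\[R\pr_*\sG=\pr_*\OO(\varphi)/v\pr_*\OO(\varphi).\]
So $e^*$ is induced by the map of sheaves $\pr_*\sG\to\sQ$, $h\mapsto h(0)$. A germ $h$ of $\pr_*\OO(\varphi)$ is a polynomial with $\|h\|_R|g|^{t-s}\|P\|_R^s\le1$. By \eqref{gain},
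\[|h(0)|\,|g|^{t-s(1-m\theta)}\le1.\]
Since $s(1-m\theta)=s/(2m+1)\ge1/q$, the germ $h(0)$ lies in $\OO(|g|^{t-1/q})$. Thus the map of sheaves is zero.
\end{proof}

\subsection{Arbitrary thresholds}

\begin{lemma}\label{variable}
Let $t\ge0$ and let $M\ge1$ be an integer with $Mt\in\Z$. Put $\fa'=(\fa,u^M)\subset\Lambda[x,u]$ and $t'=t+1/M$. If $\OO(|\fa'|^{t'})$ has no higher cohomology on $\Val(k(x,u)/\Lambda[x,u])$, then $R\Gamma(\fA,\OO(|\fa|^t))=\Lambda[x]$.
\end{lemma}
\begin{proof}
Put $R=|\fa|^{1/M}$, and cover the space by $U_1=\{|u|\le R\}$ and $U_2=\{R\le|u|\le1\}$. Our sheaf equals $\OO(|\fa|^{t'})$ on $U_1$ and $u^{-Mt-1}\OO$ on $U_2$. By Proposition \ref{disc}, its derived direct image on $\fA$ is the \v Cech complex of this covering, and this complex is graded by the powers of $u$.

The coefficient sheaves of $u^{-1}$ for $U_1$, $U_2$ and $U_1\cap U_2$ are $0$, $\OO$ and $\OO(|\fa|^t)$. Hence $(\OO(|\fa|^t)/\OO)[-1]$ is a direct summand, and $\OO(|\fa|^t)/\OO$ has no cohomology at all. Finally $R\Gamma(\fA,\OO)=\Lambda[x]$ by Corollary \ref{polydisc}.
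\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Choose $M$ with $Mt\in\Z$ and $t+1/M<\lct(\fa)$. Choose $b\ge0$ such that $\kappa=t+(b+1)/M$ is an integer, and put $\fa_b=(\fa,u_1^M,\dots,u_b^M)$. Jet schemes commute with products, and $\dim J_m(u^M)\le(m+1)(1-1/M)$. So \eqref{jets} gives
\[\lct(\fa_b)\ge\lct(\fa)+b/M>\kappa.\]
Apply Proposition \ref{lower} to $\fa_b^\kappa$ with the exponent $(t+b/M)/\kappa<1$. Then remove the variables $u_b,\dots,u_1$ by Lemma \ref{variable}.
\end{proof}

\section{Local complete intersections}

\subsection{Acyclicity}
\subsubsection{}\label{ioa}
We use inversion of adjunction in the form proved by Ishii and Reguera \cite[Theorem 3.23]{IR}. Let $Y$ be a normal local complete intersection over an algebraically closed field of any characteristic. Suppose that $Y$ is closed of codimension $c$ in a smooth variety $T$, with ideal $I$. Let $\fb\subset\OO_T$ be an ideal which is non-zero on every component of $Y$. Then
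\[\mld(Z;Y,(\fb\OO_Y)^t)=\mld(Z;T,\fb^tI^c)\]
for every nowhere dense closed $Z\subset Y$. (The theorem is stated for Mather--Jacobian discrepancies, which are the usual ones for such $Y$.) In particular, if $(Y,(\fb\OO_Y)^t)$ is log canonical and $V(\fb)\subset Y$, then $(T,\fb^tI^c)$ is log canonical.

\subsubsection{}
If $I=(f_1,\dots,f_c)$, then $I\OO$ is invertible on a space of valuations. So for every weight $\psi$ the Koszul complex gives an exact sequence
\begin{equation}\label{koszul}
0\to\OO(\psi|I|^{c-1})\to\dots\to\OO(\psi|I|)^{\binom c2}\to\OO(\psi)^{c}\to\OO(\psi|I|^{-1})\to0.
\end{equation}

\begin{thm}\label{acyclic}
Let $Y$ be a mild $B$-scheme, $\fa\subset\OO_Y$ an ideal and $t\ge0$. Assume that $(Y,\fa^t)$ is uniformly klt on every geometric fibre. Then, for $\rho:\hat Y\to Y$,
\[R\rho_*\OO(|\fa|^t)=\OO_Y.\]
In particular $R\rho_*\OO=\OO_Y$.
\end{thm}
\begin{proof}
The scheme $Y$ is normal, and $t\ord_D\fa<1$ for every prime divisor $D$ on $Y$. This gives the assertion in degree zero.

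For the higher degrees we work at a point of $Y$. Let $\Lambda$ be the local ring of its image in $B$. After base change to $\Lambda$, the point has arbitrarily small neighbourhoods of the form
\[Y=V(I)\subset\A^n_\Lambda,\qquad I=(f_1,\dots,f_c),\quad c\ge1,\]
with fibres of codimension $c$ and with integral closed fibre. We show that $H^i(\hat Y,\OO(|\fa|^t))=0$ for $i>0$ and such a $Y$.

Let $\fp\supset I$ be the ideal of the closed fibre; if $\Lambda$ is a field, then $\fp=I$. We also write $\fa$ for the preimage of $\fa$ in $\Lambda[x]$. It is not contained in $\fp$. For $b\in\Lambda[x]\setminus\fp$ put $I_b=I+(b)$. On $\fA$ define
\[\sN=\OO(|\fa|^t),\qquad\sN_b=\OO(|\fa|^t|I_b|/|I|)\subset\sN,\qquad\sM=\sN\Big/\bigcup_b\sN_b.\]
The union is filtered, because $\sN_b\subset\sN_{bb'}$.

\emph{1st Step: $H^i(\fA,\sM)=0$ for $i>0$.}
Fix $b$. There is an $\epsilon\in(0,1]$ such that $(Y,\fa^{t+\epsilon}b^\epsilon)$ is log canonical on the geometric fibres. By \ref{ioa}, every divisor $E$ over a geometric fibre of $\A^n_\Lambda$ satisfies
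\begin{align*}
A(E)&\ge c\ord_EI+\epsilon\ord_EI_b+(t+\epsilon)\ord_E\fa\\
&\ge\Bigl(1+\frac\epsilon{c+t}\Bigr)\bigl((c-1)\ord_EI+\ord_EI_b+t\ord_E\fa\bigr).
\end{align*}
The second inequality uses $\ord_EI_b\le\ord_EI$. Let $q\ge1$ with $qt\in\Z$. Then the ideals $\fa^{qt}$ and $\fa^{qt}I_b^qI^{qj}$, for $0\le j<c$, have threshold $>1/q$. By Theorem \ref{affine}, the sheaves $\sN$ and $\OO(|\fa|^t|I_b||I|^j)$ have no higher cohomology. By \eqref{koszul} the same holds for $\sN_b$, and hence for $\sM$.

\emph{2nd Step: A map $H^i(\hat Y,\OO(|\fa|^t))\to H^i(\fA,\sM)$.}
The sheaf $\sM$ is supported on the closed set
\[\fT=\{|I|<|b|\text{ for all }b\notin\fp\}.\]
For $W\in\fT$, the centre $\fq$ of $W[b^{-1}:b\notin\fp]$ satisfies $I\subset\fq\subset\fp$. Put $O_W=\Lambda[x]_\fq$. Then $O_W/IO_W$ is the function field of $Y$ or a discrete valuation ring in it, and $W$ induces a valuation ring on its residue field. Hence
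\[r(W)=(W\cap O_W)/IO_W\]
is a point of $\hat Y$.

A germ $h$ of $\OO(|\fa|^t)$ at $r(W)$ lies in $O_W/IO_W$, since $\fa\not\subset\fp$. Any lift $\tilde h\in O_W$ lies in $\sN_W$, because $h^q\fa^{qt}\subset r(W)$ implies $\tilde h^q\fa^{qt}\subset W$. The denominator of an element of $O_W$ has value $\ge|b|$ for some $b\notin\fp$. This shows that $IO_W\subset\bigcup_b(\sN_b)_W$, so that the class of $\tilde h$ in $\sM_W$ is well defined. It also shows that $\tilde h\in O_{W'}$ for all $W'\in\fT$ near $W$. Consequently $r:\fT\to\hat Y$ is continuous, and $h\mapsto\tilde h$ is a map of sheaves $r^{-1}\OO(|\fa|^t)\to\sM|_\fT$.

\emph{3rd Step: This map is injective.}
The local ring $\Lambda[x]_I$ is regular. The lexicographic valuation attached to a regular system of parameters gives a valuation ring $W_0$ which dominates it and has the same residue field. For $V\in\hat Y$, let $e(V)$ be the preimage of $V$ in $W_0$. Then $e:\hat Y\to\fT$ is continuous and $r\circ e$ is the identity. At $e(V)$, the stalk of $\sN$ lies in $W_0$, and the stalks of the $\sN_b$ lie in its maximal ideal. So reduction gives a map $e^{-1}\sM\to\OO(|\fa|^t)$, which sends $\tilde h$ to $h$. Thus $H^i(\hat Y,\OO(|\fa|^t))$ is a direct summand of $H^i(\fA,\sM)$.
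\end{proof}

\subsection{Main theorems}
We write $\omega^\bullet_Z$ for the dualizing complex of $Z$ relative to $B$, and $\omega_Z$ for its lowest cohomology sheaf. A normal Cohen--Macaulay scheme $X$ is \emph{pseudo-rational} if $\sigma_*\omega_Z=\omega_X$ for every proper birational $\sigma:Z\to X$ with $Z$ integral. Regular schemes are pseudo-rational \cite[\S4]{LT}.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $X$ be a tame quotient of $X_1$. The trace makes $\OO_X$ a direct summand of the direct image of $\OO_{X_1}$, so $X$ is Cohen--Macaulay. Theorem \ref{acyclic} and Lemma \ref{cd}(2) give $R\rho_*\OO_{\hat X}=\OO_X$. The same holds for $Y$.

(1) We have $\hat X=\hat Y$ over $S$, and hence $Rf_*\OO_X\cong Rg_*\OO_Y$.

For a proper birational $\sigma:Z\to X$ with $Z$ integral, let $C_Z$ be the cone of $\OO_X\to R\sigma_*\OO_Z$. Its cohomology sheaves are coherent, lie in the degrees $0,\dots,\dim X$, and have colimit zero as $Z$ varies. So for every $Z$ there is a $Z'$ such that $C_Z\to C_{Z'}$ is zero on cohomology sheaves. A composition of $\dim X+1$ such maps is zero in the derived category. By Grothendieck duality, the cones of the trace maps $R\sigma_*\omega_Z^\bullet\to\omega_X^\bullet$ form a pro-zero system. Therefore
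\[R^if_*\omega_X^\bullet=\varprojlim_ZR^i(f\sigma)_*\omega_Z^\bullet.\]
The schemes $Z$ which dominate the given common modification are cofinal for both $X$ and $Y$. This gives the second isomorphism.

(2) For $\sigma:Z\to Y'$ as above, pseudo-rationality provides a section of the trace $R\sigma_*\omega_Z^\bullet\to\omega^\bullet_{Y'}$. By duality, $\OO_{Y'}\to R\sigma_*\OO_Z$ has a left inverse. So $R^i\pi_*\OO_{Y'}$ injects into $\varinjlim R^i(\pi\sigma)_*\OO_Z=R^i\rho_*\OO_{\hat Y}$. This gives $R\pi_*\OO_{Y'}=\OO_Y$, and the other identity is its dual.
\end{proof}

\subsubsection{}\label{logres}
Let $Y$ be a normal integral local complete intersection over a perfect field, $\fa\neq0$ an ideal and $t\ge0$. Let $\pi:X\to Y$ be proper and birational, with $X$ smooth and $\fa\OO_X=\OO_X(-F)$. Assume that $F$ has simple normal crossing support. No condition is imposed on the exceptional locus.

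\begin{lemma}\label{uniform}
If $\lfloor tF\rfloor\le K_{X/Y}$, then $(Y,\fa^t)$ is uniformly klt over the algebraic closure.
\end{lemma}
\begin{proof}
Let $\Delta$ be the fractional part of $tF$, and choose $0<\delta\le1$ with $\Delta\le(1-\delta)F_{\rm red}$. The pair $(X,F_{\rm red})$ is log canonical. So for every $E$ and every ideal $\fb$,
\begin{align*}
A_Y(E)-t\ord_E\fa&=A_X(E)+\ord_E(K_{X/Y}-tF)\\
&\ge A_X(E)-\ord_E\Delta\ \ge\ \delta A_X(E)\ \ge\ \delta\lambda\ord_E\fb,
\end{align*}
where $\lambda=\min(1,\lct(\fb\OO_X))>0$.
\end{proof}

\begin{thm}\label{pairs}
In the situation of \ref{logres} the following are equivalent:
\begin{enumerate}
\item $\lfloor tF\rfloor\le K_{X/Y}$.
\item $R\pi_*\OO_X(\lfloor tF\rfloor)=\OO_Y$.
\item $R\pi_*\omega_X(-\lfloor tF\rfloor)=\omega_Y$.
\end{enumerate}
\end{thm}
\begin{proof}
Conditions (2) and (3) are dual to each other, and (3) in degree zero implies (1). Assume (1). Let $\Delta$ be the fractional part of $tF$, and let $\mathfrak c=\OO_X(-q\Delta)$, where $qt\in\Z$. On $\hat X=\hat Y$, the sheaf $\OO(|\fa|^t)$ is the tensor product of $\OO(|\mathfrak c|^{1/q})$ with the pullback of $\OO_X(\lfloor tF\rfloor)$. By Lemma \ref{uniform}, Theorem \ref{acyclic} applies both to $(X,\mathfrak c^{1/q})$ and to $(Y,\fa^t)$. So the derived direct image of $\OO(|\fa|^t)$ is $\OO_X(\lfloor tF\rfloor)$ on $X$ and $\OO_Y$ on $Y$.
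\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By duality, only the implication from (1) to (2) needs proof. Condition (1) means $K_{X/Y}\ge0$. Over a perfect field we apply Theorem \ref{pairs} with $\fa=\OO_Y$.

Over an imperfect field of characteristic $p$, the morphism $\pi$ descends, together with the hypotheses, to a finitely generated subfield. By flat base change it suffices to treat this subfield. We spread $\pi$ out over a smooth $\mathbb F_p$-variety with this function field. After shrinking the base, the source is smooth over $\mathbb F_p$, the target is a normal local complete intersection, and the relative canonical divisor is effective. We apply the case of the perfect field $\mathbb F_p$ and pass to the generic fibre.
\end{proof}

\section{Log canonical singularities}

We call a reduced local complete intersection over a perfect field \emph{log canonical} if $\lct(I)=c$ for the ideal $I$ of every local embedding of codimension $c\ge1$ in a smooth variety. By \ref{ioa} this is the usual notion for normal schemes. Normal crossing singularities are also log canonical.

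\subsection{The Du Bois property}
In characteristic zero, the conclusion of the next theorem is Schwede's criterion for Du Bois singularities \cite{Sch}, and it holds for all log canonical singularities \cite{KK}.

\begin{thm}
Let $Y$ be a log canonical local complete intersection, closed of codimension $c\ge1$ in a smooth variety $T$ over a perfect field. Let $\pi:X\to T$ be proper and birational, with $X$ smooth. Assume that $F=\pi^{-1}(Y)$ is a divisor whose reduction $E$ has simple normal crossings. Then $R\pi_*\OO_E=\OO_Y$.
\end{thm}
\begin{proof}
We may assume that the ideal $I$ of $Y$ has $c$ generators. For $0\le t<c$ we have $A_T-t\ord I\ge(1-t/c)A_T$, so $(T,I^t)$ is uniformly klt. Let $\epsilon>0$ be small, and apply Theorem \ref{acyclic} to the terms of \eqref{koszul} with $\psi=|I|^{1-\epsilon}$. We find that $R\rho_*\OO(|I|^{-\epsilon})$ is the Koszul resolution of $I$.

On $X$ we have $\lfloor-\epsilon F\rfloor=-E$. As in the proof of Theorem \ref{pairs}, the derived direct image of $\OO(|I|^{-\epsilon})$ on $X$ is $\OO_X(-E)$. Hence $R\pi_*\OO_X(-E)=I$ inside $R\pi_*\OO_X=\OO_T$.
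\end{proof}

\subsection{Log canonical reduction}
If the generic fibre is smooth, the condition on the special fibre in Theorem \ref{thm1}(2) can be weakened.

\begin{thm}\label{stable}
Let $\Lambda$ be an excellent discrete valuation ring. Let $Y$ be an integral flat $\Lambda$-scheme with smooth generic fibre, whose geometric special fibre is a log canonical local complete intersection. Let $\pi:X\to Y$ be proper, birational, and an isomorphism on the generic fibre. Assume that $X$ is regular and that its special fibre has simple normal crossing support. Then
\[R\pi_*\OO_X=\OO_Y,\qquad R\pi_*\omega_X=\omega_Y.\]
\end{thm}
\begin{proof}
The scheme $Y$ is normal. We may assume that $Y=V(I)\subset\A^n_\Lambda$, where $I$ has $c$ generators and $\lct(I)\ge c$. It suffices to show that $H^i(X,\OO_X)=0$ for $i>0$. Let $\varpi$ be a uniformizer. Choose $\sigma>0$ such that $\sigma\operatorname{div}_X\varpi$ has coefficients $<1$.

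\emph{1st Step: $H^i(X,\OO_X)\to H^i(\hat Y,\OO(|\varpi|^\sigma))$ is injective.}
The pair $(X,\sigma\operatorname{div}\varpi)$ is klt. So on a normal $Z$ which is proper and birational over $X$, the direct image $\OO_Z(\lfloor\sigma\operatorname{div}\varpi\rfloor)$ of $\OO(|\varpi|^\sigma)$ is contained in $\omega_{Z/X}$. The trace gives a left inverse on cohomology, and we pass to the limit over $Z$.

\emph{2nd Step: An acyclic sheaf.}
Put $I_N=I+(\varpi^N)$. With $N\ge0$ and $0\le\sigma'<\sigma$ varying, define on $\fA$
\[\sN=\bigcup_{\sigma'}\OO(|\varpi|^{\sigma'}),\qquad\sN'=\bigcup_{N,\sigma'}\OO(|\varpi|^{\sigma'}|I_N|/|I|),\qquad\sM=\sN/\sN'.\]
The vanishing in Theorem \ref{affine} persists if the weight is multiplied by $|\varpi|^{j/q}$ with $q$ prime to $p$. To see this, apply the theorem over $\Lambda[\varpi^{1/q}]$ and use Lemma \ref{cd}(2). Thus $\sN$ has no higher cohomology.

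For $0\le j<c$ and $0<\epsilon<1$ we have
\[\OO(|\varpi|^{\sigma'}|I_N||I|^j)\subset\OO(|\varpi|^{\sigma'+N\epsilon}|I_N|^{1-\epsilon}|I|^j)\subset\OO(|\varpi|^{\sigma'+N\epsilon}|I_N||I|^j).\]
Take $\sigma',\epsilon\in\Z_{(p)}$ with $\sigma'+N\epsilon<\sigma$. The middle sheaf has no higher cohomology, since $I\subset I_N$ and $j+1-\epsilon<c$. Passing to the union in \eqref{koszul}, we see that $\sN'$ has no higher cohomology. Hence neither has $\sM$.

\emph{3rd Step: A factorization.}
The sheaf $\sM$ is supported on $\fT=\{|I|<|\varpi|^N\text{ for all }N\}$. For $W\in\fT$, the centre $y$ of $W[1/\varpi]$ lies on the common generic fibre of $X$ and $Y$. The valuation ring which $W$ induces on the residue field of $y$ has a centre $r(W)\in X$, because $\pi$ is proper.

A germ $h\in\OO_{X,r(W)}\subset\OO_{Y,y}$ lifts to $\Lambda[x]_y$. The lift lies in $W$, and it is unique modulo $IW[1/\varpi]\subset\sN'_W$. Its denominator has value $\ge|\varpi|^N$ for some $N$, so the same lift serves on a neighbourhood of $W$ in $\fT$. Applying this to generators of an affine neighbourhood of $r(W)$, we see that $r:\fT\to X$ is continuous. We obtain a map $r^{-1}\OO_X\to\sM|_\fT$.

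Let $e:\hat Y\to\fT$ be as in the proof of Theorem \ref{acyclic}. Then $r\circ e$ is the projection $\hat Y\to X$, and reduction maps $e^{-1}\sM$ to $\OO(|\varpi|^\sigma)$. So the injection of the first step factors through $H^i(\fA,\sM)=0$.
\end{proof}

\subsection{Open questions}\label{questions}
The best possible statement for local complete intersections would be that $R\rho_*\OO=\OO_Y$ for every excellent pseudo-rational one. Among schemes of finite type over $B$, we fall short of this in two respects.

\subsubsection{}
Can ``uniformly klt'' be replaced by ``canonical'' in Theorem \ref{thm1}? We have shown this only when the geometric fibres admit resolutions.

\subsubsection{}
Does Theorem \ref{thm2} hold in mixed characteristic with no condition on the special fibre? The curves of Proposition \ref{curve} move points only inside the fibres over $B$, and this is the reason for the hypotheses of Theorems \ref{thm1} and \ref{stable}.

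\end{document}
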